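# On the postulation of general embeddings of an $n$-fold in $\mathbb P^r$, $r\ge 2n+1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective variety of dimension $n$, let $A$ be an ample line bundle on $X$, and let $r\ge 2n+1$. We show that, for all large $d$, the embedding of $X$ in $\mathbb P^r$ given by $r+1$ general sections of $A^d$ has maximal rank. This determines its Hilbert function and its regularity. The bound on $r$ is sharp for every $X$.

**MSC:** 14N05, 13D40.

**Keywords:** maximal rank; general projection; Hilbert function; Veronese variety; degeneration.

## 1. Introduction.

How many hypersurfaces of each degree contain a general projection of a projective variety? Let $X$ be smooth, irreducible and projective of dimension $n\geq 1$, and let $L$ be very ample on $X$. Any $r+1$ sections of $L$ give restriction maps
$$\rho_k:H^0(\mathcal O_{\mathbb P^r}(k))\to H^0(X,L^k).$$
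We say that the corresponding map to $\mathbb P^r$ has *maximal rank* if each $\rho_k$ is injective or surjective. If $r\ge 2n+1$ and the sections are general, the map is an embedding, and one expects maximal rank when $L$ is positive enough.

For curves much is known. General rational space curves have maximal rank ([Hi]), general projections of curves of large degree are treated in [B-E1] and [B-E2], and the Maximal Rank Conjecture for curves with general moduli is proved in [Lar]. In higher dimension, projections of ruled and Veronese varieties are studied in [B-E3], and general parametric surfaces and threefolds in [C-O-R]. For $X=\mathbb P^n$ the problem is to find the Hilbert function of the algebra generated by general forms of one degree. This question is posed in [Bo-C]. Some positivity is needed, since the products of eight general quadrics in four variables do not span the quartics ([Bo-C]). Here we solve the problem in large degree for every $X$ and every $r$.

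**Theorem 1.1.** *Let $A$ be an ample line bundle on $X$ and let $r\ge 2n+1$. There is an integer $d_0=d_0(X,A,r)$ such that, for $d\ge d_0$, the embedding $X\subset\mathbb P^r$ given by $r+1$ general sections of $L=A^d$ has maximal rank. If $k^*$ is the least positive integer with $\binom{k^*+r}{r}\ge h^0(L^{k^*})$, then $X$ lies on no hypersurface of degree $<k^*$, and its ideal has regularity $k^*+1$.*

For $r\le n$ general sections are algebraically independent, so every $\rho_k$ is injective. The remaining range is elementary, and shows that the bound in Theorem 1.1 is sharp.

**Theorem 1.2.** *If $n<r\le 2n$ and $d\gg0$, the map $X\to\mathbb P^r$ given by $r+1$ general sections of $A^d$ does not have maximal rank.*

For Veronese varieties Theorem 1.1 reads as follows.

**Corollary 1.3.** *Fix $r\ge 2n+1$. For $d\gg0$, the algebra generated by $r+1$ general forms of degree $d$ in $n+1$ variables has Hilbert function $\min\{\binom{k+r}{r},\binom{kd+n}{n}\}$.*

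To prove Theorem 1.1 we degenerate $X$ to the union of a blow-up $Y$ of relatively small degree and of many copies of $\mathbb P^n$. Most of these copies move almost freely. We show that they impose the expected number of conditions in degree $k$, up to an error $O(k^{2n})$. The other copies collide in groups and leave movable embedded components of dimensions $n-1,\dots,0$. These remove the error one order at a time. For $r=2n+1$ each error has the same order as the contribution of the next components, so the colliding groups must be large.

The use of embedded components to adjust the number of conditions goes back to [Hi] and [H-H]. We also extend the stationarity argument of Ådlandsvik, Nenashev, and Blomenhofer and Casarotti (see [N], [Bl-C1], [Bl-C2]). That argument concerns independent general translates in an irreducible representation. Our components are attached to $Y$, and Lemma 2.5 takes the place of irreducibility.

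The ground field is $\mathbb C$. The proof gives no explicit value for $d_0$.

## 2. Preliminaries and proof of Theorem 1.2.

**2.1.** Let $\mathbb P^r$ be the space of lines in a vector space $V$. Set $S=\operatorname{Sym}V^*$ and $N(k)=\binom{k+r}{r}$. The ring $S$ acts on $\operatorname{Sym}V$ by differentiation. For a closed subscheme $Z\subset\mathbb P^r$ put
$$\langle Z\rangle_k=(I_Z)_k^\perp\subset \operatorname{Sym}^kV .$$
We have $\langle Z\cup Z'\rangle_k=\langle Z\rangle_k+\langle Z'\rangle_k$. A form $\varphi\in S_j$ maps $\langle Z\rangle_k$ to $\langle Z\rangle_{k-j}$, and this map depends only on $\varphi$ modulo $I_Z$. If $Z$ is the flat limit of schemes $Z_\tau$, then $\langle Z\rangle_k\subset\lim\langle Z_\tau\rangle_k$. We write $\deg L$ for the top self-intersection of $L$.

**2.2.** Besides Castelnuovo–Mumford regularity ([Laz], §1.8), we use three known results.

* Gotzmann ([Laz], §1.8): the regularity of $\mathcal I_Z$ is bounded in terms of the Hilbert polynomial of $Z$. Beyond this bound $\dim\langle Z\rangle_k=\chi(\mathcal O_Z(k))$.
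* Fujita ([Laz], Theorem 1.4.35): if $\mathcal H$ is ample and $\mathcal F$ is coherent on a projective scheme, there is $e_0$ such that $H^i(\mathcal F\otimes\mathcal H^e\otimes\mathcal N)=0$ for all $i>0$, $e\ge e_0$ and nef $\mathcal N$.
* Alexander–Hirschowitz ([A-H], Theorem 1.1): let $\mathcal M,\mathcal H$ be line bundles on a projective variety, with $\mathcal H$ ample, and fix $m$. For $e\gg0$, every general union of points of multiplicity at most $m$ imposes conditions of maximal rank on $H^0(\mathcal M\otimes\mathcal H^e)$.

Part (a) of the next lemma is the stationarity argument mentioned above, and part (b) is standard.

**Lemma 2.3.** *Let $R$ be an irreducible representation of a connected algebraic group.*

(a) *Let $W_1,\dots,W_t\subset R$ have dimension at most $w$, with $\sum\dim W_i+w^2\le\dim R$. Then the sum of general translates $g_iW_i$ is direct.*

(b) *For subspaces $U,K\subset R$ and general $g$ we have $\dim(U\cap gK)\le\dim U\cdot\dim K/\dim R$.*

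**Proof.** (a) Suppose that $U=g_1W_1\cap\sum_{i>1}g_iW_i\neq0$. If $U$ depends on some $g_i$ with $i>1$, append another general translate of $W_i$. This enlarges $U$. After at most $w-1$ such steps $U$ depends on $g_1$ only, so $U=g_1U_0$ by equivariance. The sum of the other translates then contains all translates of $U_0$, and so equals $R$. This contradicts the dimension hypothesis.

(b) Let $h(U)$ be the general value of $\dim(U\cap gK)$. It is invariant under translation, and $h(U+U')+h(U\cap U')\ge h(U)+h(U')$. Hence the subspaces maximizing $h(U)/\dim U$ are closed under sums. The largest one is invariant, so it is $R$. ∎

**Notations 2.4.** Assume $r\ge 2n+1$. Fix $m\ge3$ and a basis $v_0,\dots,v_r$ of $V$, with dual basis $x_0,\dots,x_r$. Let $G\subset GL(V)$ be the stabilizer of the hyperplane $H=\{x_0=0\}$. Let $\Gamma\subset\mathbb P^r$ be the closure of the image of
$$\gamma(t)=v_0+\sum_{a=1}^n t_a^{m-2}v_a+\sum_{a=1}^n t_av_{n+a},\qquad t\in\mathbb C^n .$$
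Its equations are $x_{n+a}^{m-2}=x_ax_0^{m-3}$ for $1\le a\le n$, and $x_j=0$ for $j>2n$. So $S/I_\Gamma$ is free over $\mathbb C[x_0,\dots,x_n]$, with basis the monomials $z^\alpha=\prod_a x_{n+a}^{\alpha_a}$, $0\le\alpha_a<m-2$. We set $\omega(k)=\dim\langle\Gamma\rangle_k\sim(m-2)^nk^n/n!$.

The following lemma is a variant of Green's restriction theorem [G].

**Lemma 2.5.** *Let $k$ be large with respect to $m$ and $r$, and write $N=N(k)$, $\omega=\omega(k)$. Let $B\subset\operatorname{Sym}^kV$ be a subspace, and let $u=\dim(B\cap\langle g\Gamma\rangle_k)$ for general $g\in G$.*

(a) $\dim B\ge\frac{3N}{2\omega}\min\{u,\frac25\omega\}$.

(b) *If $\omega-u\le\frac34\omega$, then $N-\dim B\le\frac{4N}{5\omega}(\omega-u)$.*

**Proof.** First let $I'\subset S_j$ be strongly stable. This means that it is spanned by monomials and is closed under replacing a variable by one of smaller index. Put $\iota'=\dim I'/N(j)$. Let $\lambda=1-\theta$ be the proportion of the degree $j$ monomials in $x_0,\dots,x_n$ that lie in $I'$. We claim that
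$$\iota'\le\lambda(\lambda+n^2/j),\qquad 1-\iota'\ge\theta(2-\theta-n^2/j).\tag{1}$$

Encode a monomial $x^\beta$ by the multiset of the $r$ partial sums $\beta_0+\dots+\beta_{i-1}\in\{0,\dots,j\}$, $1\le i\le r$. In the same way, multisets of size $n$ encode monomials in $x_0,\dots,x_n$. By strong stability, if $x^\beta\in I'$, then each of its submultisets of size $n$ encodes a monomial of $I'$.

A uniformly random multiset is obtained from an urn that initially has one ball of each colour $0,\dots,j$, by returning each drawn ball together with a new one of the same colour. Compare the first $n$ draws with the next $n$. Given the first $n$, the next $n$ follow the law of a new urn unless one of the first $n$ added balls is drawn. That has probability at most $n^2/j$. So the two groups both encode monomials of $I'$ with probability at most $\lambda(\lambda+n^2/j)$, and neither does with probability at most $\theta(\theta+n^2/j)$. Each group alone is uniformly distributed. This proves (1).

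Now $G$ contains the Borel subgroup preserving the flag $\langle x_0\rangle\subset\langle x_0,x_1\rangle\subset\cdots$. The closure of the orbit of $B^\perp$ under this subgroup contains a fixed point $I$, which is strongly stable. By semicontinuity the image of $I$ in $S/I_\Gamma$ has dimension at most $\omega-u$. The spaces $(I:z^\alpha)\subset S_{k-|\alpha|}$ are strongly stable; let $\lambda_\alpha=1-\theta_\alpha$ be their proportions as above. Counting basis monomials gives
$$\sum_\alpha\lambda_\alpha\binom{k-|\alpha|+n}{n}\le\omega-u .$$
Put $\bar\lambda=1-u/\omega$. Then $\lambda_0\le m^n\bar\lambda$, and we can fix $\alpha$ with $\lambda_\alpha\le\bar\lambda$.

(a) We have $\dim B\ge\operatorname{codim}(I:z^\alpha)$ and $\theta_\alpha\ge u/\omega$. By (1), $\dim B\ge(\frac85-o(1))N\min\{u/\omega,\frac25\}$.

(b) Put $\iota=\dim I/N$. Applying (1) to $I$ gives $\iota\le m^n\bar\lambda(m^n\bar\lambda+n^2/k)$. This is at most $\frac45\bar\lambda$ if $\bar\lambda\le 1/(2m^{2n})$. Applying (1) to $(I:z^\alpha)$ gives $\iota\le\bar\lambda^2+O(1/k)$. This is at most $\frac45\bar\lambda$ if $1/(2m^{2n})\le\bar\lambda\le\frac34$. ∎

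**Lemma 2.6.** *Let $k$ be large with respect to $m$ and $n$, let $j\le k/(20n)$, and let $U\subset\langle\Gamma\rangle_k$. For general $\varphi\in S_j$ we have $\dim(\varphi\cdot U)\ge\frac9{10}\dim U$.*

**Proof.** It is enough to treat $\varphi=\ell^j$, with $\ell$ a general linear form in $x_0,\dots,x_n$. The space $\langle\Gamma\rangle_k$ is the direct sum of the duals of the spaces $\mathbb C[x_0,\dots,x_n]_{k-|\alpha|}$, and $\varphi$ respects this decomposition. In each summand the kernel of $\varphi$ is a general $GL_{n+1}$-translate of a subspace of relative dimension at most $nj/(k-|\alpha|)\le\frac1{10}$. Filter by the summands and apply Lemma 2.3(b) to the graded pieces of $U$. ∎

**Proof of Theorem 1.2.** Since $r>n$, we have $N(k)>h^0(L^k)$ for $k\gg0$. Maximal rank would make these $\rho_k$ surjective, so $X$ would be embedded in $\mathbb P^r\subset\mathbb P^{2n}$. The self-intersection formula then gives
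$$(\deg L)^2=\int_X(1+c_1(L))^{2n+1}c(T_X)^{-1}.$$
The left side has degree $2n$ in $d$, and the right side has degree at most $n$. This is impossible for $d\gg0$. ∎

## 3. Proof of Theorem 1.1.

From now on $r\ge2n+1$ and $L=A^d$.

### 3.1 Reduction to a statement on sums of subspaces.

**Proposition 3.1.1.** *There is a constant $c_0=c_0(n,r)$ with the following property. Fix $0<\delta<1$ and $m$ with $m^n>(1-\delta/2)(m+1)\cdots(m+n)$. For $d\gg0$ there is an integer $s$ with*
$$(1-\delta)\deg L\le sm^n\le\deg L$$
*such that the blow-up $Y$ of $X$ at $s$ general points, with exceptional divisor $E=\sum E_j$ and $M=L(-mE)$, satisfies:*

(i) *$M(-E)$ is globally generated and $H^1(M(-E))=H^1(M)=0$;*

(ii) *$r+1$ general sections of $M$ embed $Y$ in $\mathbb P^r$, and $\mathcal I_Y$ has regularity at most $c_0(\delta\deg L)^{1/(r-n)}$.*

**Proof.** *Step 1: cutting $X$ into bounded pieces.* Let $A^c$ be very ample, and let $\pi:X\to\mathbb P^n$ be given by $n+1$ general sections of it. This map is finite and flat, and the coordinate hyperplanes pull back to a divisor with simple normal crossings.

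For a large integer $l$, cut the simplex $\Delta=\{0\le b_1\le\dots\le b_n\le l\}$ into cells by the walls $b_i=j$, where $0<j<l$ and $j\equiv i \pmod n$. Let $\vartheta(b)$ be the sum of $\max\{j-b_i,0\}$ over all walls, and let $\Pi$ be the polyhedron lying above the graph of $\vartheta$. As in [M], $\Pi$ defines a toric degeneration $(\mathcal P,\mathcal H)\to\mathbb A^1$ of $(\mathbb P^n,\mathcal O(l))$. Its central fibre $\mathcal P_0$ is the reduced union of the toric varieties of the cells.

At a vertex of the subdivision, each maximal run of equal coordinates satisfies exactly one equation among $b_1=0$, $b_n=l$ and the walls. So exactly $n$ walls and facets of $\Delta$ pass through the vertex, and their normals form a lattice basis. Hence $\mathcal H$ is relatively very ample, and $\mathcal P_0$ is locally a product of nodes and an affine space.

Write $b=b'+b''$ with $b'_i=\min\{b_i,l-1\}$. Then $\vartheta(b)=\vartheta(b')$, and $\vartheta$ is non-increasing in each variable. Therefore $\Pi$ is the Minkowski sum of $\Pi\cap\{b_n\le l-1\}$ and $(\frac1l\Delta)\times\mathbb R_{\ge0}$. This gives a toric morphism $\mathcal P\to\mathbb P^n\times\mathbb A^1$, which is an isomorphism over $\mathbb A^1\setminus\{0\}$.

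Put $\mathcal X=X\times_{\mathbb P^n}\mathcal P$. This is a flat degeneration of $X$. By the normal crossing condition the map $(\mathbb C^*)^n\times X\to\mathbb P^n$, $(t,x)\mapsto t\pi(x)$, is smooth. So the central fibre $X_0$ is also, analytically locally, a product of nodes and an affine space.

Call the part $X_\sigma$ of $X_0$ over a cell $\sigma$ a *piece*. The pieces, with their strata and line bundles, belong to a finite list independent of $l$. All but $O(l^{n-1})$ cells miss the boundary of $\Delta$. Such a cell is a cube on which $\vartheta$ decreases strictly in each variable, so its toric variety is contracted to a torus-fixed point of $\mathbb P^n$. The corresponding piece is a disjoint union of copies of $K=(\mathbb P^1)^n$, on which $A$ is trivial.

*Step 2: the points.* Fix $e$ large, independently of $l$. By the Alexander–Hirschowitz theorem,
$$q=\Big\lfloor h^0(K,\mathcal H^{e-2}(-\partial K))\Big/\tbinom{m+n}{n}\Big\rfloor$$
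general points of multiplicity $m+1$ impose independent conditions on $\mathcal H^{e-2}(-\partial K)$, where $\partial K$ is the toric boundary. For $e$ large, $qm^n/\deg(\mathcal H^e|_K)$ lies between $1-\delta/2$ and $1$. Mark these $q$ points on every copy of $K$. Let $s$ be the total number of marked points and $\mathcal I$ their ideal sheaf.

Choose $a_0$ with $A^a$ very ample for $a\ge a_0$. Write $d=a+cel$ with $a_0\le a<a_0+ce$, and put $\mathcal L=A^a\boxtimes\mathcal H^e$. On the general fibre $\mathcal L$ is $L$, and the stated bounds for $s$ hold when $d\gg0$.

Let $\mathcal N$ be $\mathcal H^{e-1}$ or $\mathcal L$, and let $j\in\{m,m+1\}$. Fujita's theorem and the choice of the points give
$$H^i(X_\sigma,\mathcal I^j\,\mathcal I_{Z\cap X_\sigma}\otimes\mathcal N)=0\qquad(i>0)$$
for every union $Z$ of other pieces. Adding one piece at a time, we find that $H^1(X_0,\mathcal I^j\mathcal N)=0$, and that sections of $\mathcal I^j\mathcal N$ on any union of pieces extend to $X_0$. The sheaf $\mathcal I^j\mathcal H^{e-1}$ is globally generated on each piece (on $K$ it is $0$-regular), and hence on $X_0$.

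Let $Y_0$ be the blow-up of the marked points and $M_0=\mathcal L(-mE)$. Then (i) holds for $(Y_0,M_0)$. Moreover $M_0$ is very ample, because $A^a\boxtimes\mathcal H$ is very ample on $X_0$.

*Step 3: the regularity.* Along a stratum of codimension $p$, the tangent spaces of $Y_0$ have dimension at most $n+p$. Its secant lines and tangent spaces thus fill a set of dimension at most $2n+1$. So $r+1$ general sections of $M_0$ embed $Y_0$.

The degrees of the pieces $Y_\sigma$ add up to at most $\delta\deg L$. By the extension property, pairwise disjoint pieces are embedded as independent general translates. Put $k_0=\lceil(2\,r!\,\delta\deg L)^{1/(r-n)}\rceil$. Since $k_0^{2n}=o(k_0^r)$, Lemma 2.3(a) shows that the spaces $\langle Y_\sigma\rangle_{k_0}$ of pairwise disjoint pieces are independent.

Let $Z$ be a union of pieces other than $Y_\sigma$. Write $Z=Z'\cup Z''$, where $Z'$ consists of the pieces meeting $Y_\sigma$ and $Z''$ of the rest. Colour the cells with $2^n$ colours, by the parities of their positions among the walls. Cells of one colour are disjoint. Multiplying forms, one for each colour, we see that every form of degree at least $2^nk_0$ agrees on $Y_\sigma$ with a form vanishing on $Z''$.

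The schemes $Z'$ and $Z'\cup Y_\sigma$ have regularity at most some $c_1$ independent of $d$. For $k\ge2^nk_0+c_1$, a section of $\mathcal O_{Y_\sigma}(k)$ vanishing on $Z\cap Y_\sigma$ is therefore the restriction of a sum $\sum\varphi_iF_i$ with $F_i\in(I_{Z'})_{c_1}$. We may take the $\varphi_i$ in $I_{Z''}$. So the section lifts to $I_Z$.

Adding the pieces one at a time gives $H^1(\mathcal I_{Y_0}(k))=0$ for these $k$. In the same way the higher cohomology of $\mathcal O_{Y_0}(k)$ vanishes beyond a bound independent of $d$. Thus $Y_0$ has regularity at most $2^nk_0+O(1)$.

Finally, extend the marked points to local sections of $\mathcal X\to\mathbb A^1$ and blow these up. Since $H^1(M_0)=0$, the sections of $M_0$ extend. By openness, (i) and (ii) hold for the nearby fibres, and then for general points of $X$. ∎

**Notations 3.1.2.** Let $k$ be $k^*-1$ or $k^*$, and write $N=N(k)$ and $\langle Z\rangle=\langle Z\rangle_k$. As $d\to\infty$ we have $k\to\infty$ and
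$$N\sim k^r/r!\sim k^n\deg L/n!.\tag{2}$$
Put $\eta=1/(40r(n+2))$ and $k_1=\lfloor\eta k\rfloor$. Fix $0<\delta\le\frac1{100}$ so small that $4\delta<\eta^{r-n}$ and that the bound in Proposition 3.1.1(ii) is at most $k_1$ for $d\gg0$. Then fix $m\geq 3$ as in that proposition, with $(m-2)^n\ge(1-\delta)m^n$. We get $s$ and $Y\subset\mathbb P^r$. By (2), $s$ has order $k^{r-n}$, and $r-n\ge n+1$. Set
$$w_n=\binom{mk+n-1}{n}.$$
The integer $d$ is always taken large after all other constants have been chosen.

**3.1.3. The degeneration.** Choose bases of the tangent spaces of $X$ and of the fibres of $L$ at the $s$ points. The embedding of $Y$ then restricts on $E_j\cong\mathbb P^{n-1}$ to a homogeneous polynomial map $\varepsilon_j:\mathbb C^n\to V$ of degree $m$. By Proposition 3.1.1(i), the $\varepsilon_j$ are general and independent. A *block* over $E_j$ is a polynomial map $f_j:\mathbb C^n\to V$ with leading form $\varepsilon_j$. Let $\langle f_j\rangle$ be the span of the vectors $f_j(t)^k$.

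Blow up the $s$ points in the central fibre of $X\times\mathbb A^1$, and twist $L$ by $-m$ times the exceptional divisor. The new central fibre is $(Y,M)$ with a copy of $(\mathbb P^n,\mathcal O(m))$ glued along each $E_j$. Its line bundle has $H^1=0$. So the sections given by the embedding of $Y$ and by any blocks extend to the family. By semicontinuity,
$$\operatorname{rank}\rho_k\ge\dim\Big(\langle Y\rangle+\sum_j\langle f_j\rangle\Big),\qquad h^0(L^k)\le h^0(M^k)+sw_n.\tag{3}$$
The first inequality persists if sums of the $\langle f_j\rangle$ are replaced by subspaces of their limits, with the $\varepsilon_j$ fixed. We use two kinds of limits.

**Lemma 3.1.4.** *Choose the following data in general position: a basis of $V$, homogeneous maps $\varepsilon:\mathbb C^n\to V$ of degree $m$ and $\varepsilon':\mathbb C^n\to H$ of degree $m-1$, a polynomial map $f'$ of degree $<m$, and $g\in G$. Let $Z(g)$ be the flat limit, for $\tau\to0$, of the images of $\mathbb P^n$ under*
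$$f_\tau(t)=\varepsilon(t)+\varepsilon'(t)+\tau^{2m-3}g\gamma(t/\tau^2)+\tau^{2m}f'(t).$$
*Then $Z(g)$ is smooth along $E=\varepsilon(\mathbb P^{n-1})$, and it contains $g\Gamma$, which misses $E$. There is a form $\psi$, independent of $g$ and vanishing on $Z(g)$ near $E$, such that $(I_{Z(g)}:\psi)=I_{g\Gamma}$.*

**Proof.** For general $\tau$ the map $f_\tau$ is general, so it embeds $\mathbb P^n$. Blow up $\mathbb P^n\times\mathbb A^1$ at $t=\tau=0$, and then at $t/\tau=\tau=0$. The central fibre is a chain of three components, with coordinates $t$, $t/\tau$ and $t/\tau^2$. The dominant terms of $f_\tau$ on them are
$$\varepsilon+\varepsilon',\qquad\varepsilon'+g\gamma_\infty,\qquad g\gamma,$$
where $\gamma_\infty$ is the leading form of $\gamma$. For each $t\ne0$, the vector $\varepsilon'(t)$ is independent of $\varepsilon(t)$, and also of $g\gamma_\infty(t)$. So there are no base points, and the $f_\tau$ extend to a morphism on the blow-up.

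Since $\varepsilon$ is general and $r>2n$, a dimension count shows that the central fibre is embedded over a neighbourhood of $E$, with only the first component mapping there. The second component and the hyperplane at infinity of the third map into $H$. So the central fibre is also embedded over the complement of $H$ and of the image of the first component, and there its image is $g\Gamma$. Over these open sets $Z(g)$ coincides with the image of the central fibre. Take for $\psi$ a high power of $x_0\psi_0$, where $\psi_0$ is a general form of fixed large degree vanishing on the image of the first component. ∎

We call $C=Z(g)\cap\{\psi=0\}$ the *collar* of $Z(g)$. It has degree $m^n-(m-2)^n\le\delta m^n$. For large $k$, the kernel of $\psi$ on $\langle Z(g)\rangle$ is $\langle C\rangle$, and its image lies in $\langle g\Gamma\rangle_{k-\deg\psi}$.

**Lemma 3.1.5.** *Fix $0\le i<n$ and $\mu\ge2$. Let $\varepsilon_1,\dots,\varepsilon_\mu$ be general, and let $E$ be the union of their images. There are $n$-dimensional schemes $Z^0\subset Z(p)$, where $p$ varies in a flag variety and $Z^0$ does not depend on $p$, such that for general $p,p'$ and large $k$:*

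(a) *$Z^0$ and $Z(p)$ contain $E$, and near $E$ they are equal and smooth of dimension $n$;*

(b) *$\langle Z(p)\rangle$ has dimension $\mu\binom{mk+n}{n}$ and lies in a limit of spaces $\sum_{j=1}^\mu\langle f_j\rangle$;*

(c) *$w:=\dim\langle Z(p)\rangle/\langle Z^0\rangle\sim\binom{\mu-1+n-i}{n-i+1}\frac{k^i}{i!}$, and $w=1$ if $i=0$ and $\mu=2$;*

(d) *$\dim(\langle Z(p)\rangle+\langle Z(p')\rangle)/\langle Z^0\rangle\ge\frac32w$.*

**Proof.** Take general vectors $v_0,\dots,v_n,y_0,\dots,y_n\in V$. They are independent because $r\ge2n+1$. Let $\Lambda_a$ be the span of $v_0,\dots,v_a$. Take general isomorphisms $\lambda_j:\mathbb C\oplus\mathbb C^n\to\Lambda_n$, and general polynomial maps $q_j$ with terms of degrees $2,\dots,m$ and leading form $\varepsilon_j$.

Let $R$ be the disjoint union of $\mu$ copies of the blow-up of $\mathbb P^n$ at the origin, with exceptional divisor $E'$. Define $f:R\to\mathbb P^r$ on the $j$-th copy by $\lambda_j(0,t)+q_j(t)$.

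*The limit.* Let $\nu$ be a linear map from $\Lambda_n$ to the span of the $y_a$, and put $\tilde\lambda_j=(1+j\tau\nu)\lambda_j$. Consider the blocks $\tilde\lambda_j(\tau',t)+q_j(t)$. For $\tau'\to0$, the limit of the span of the $j$-th block contains $\operatorname{Sym}^k(\operatorname{im}\tilde\lambda_j)$ and the vectors $(\tilde\lambda_j(0,t)+q_j(t))^k$. Now let $\tau\to0$ and take divided differences in $j$. The limit of the sum contains $\langle f(R)\rangle$ and the spaces $\nu^h(\operatorname{Sym}^k\Lambda_n)$ for $h<\mu$. Here $\nu$ acts as a derivation killing the $y_a$.

Finally take $\nu(v_a)=\xi^{n-a}y_a$ and let $\xi\to0$. The dominant term of $\nu^h(v^\beta)$ is obtained by replacing the $h$ factors $v_a$ of highest index by the corresponding $y_a$. So the limit contains $\langle f(R)\rangle+\Theta_k$, where
$$\Theta_k=\bigoplus_{|\alpha|<\mu}y^\alpha\operatorname{Sym}^{k-|\alpha|}\Lambda_{a(\alpha)} .$$
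Here $a(\alpha)$ is the least $a$ with $\alpha_a\ne0$, and $a(0)=n$. For each $h<\mu$, the monomials with $|\alpha|=h$ correspond bijectively to the monomials $v^\beta$ of degree $k$. Hence $\dim\Theta_k=\mu\binom{k+n}{n}$.

The space $\bigoplus_k\Theta_k$ is closed under differentiation. So for large $k$ we have $\Theta_k=\langle\Omega\rangle$ for a scheme $\Omega$ supported on $\mathbb P\Lambda_n$. In the same way the summands with $a(\alpha)>i$ define $\Omega^0\subset\Omega$, and $\Omega^0=\Omega$ outside $\mathbb P\Lambda_i$. Let $p$ be the flag $\Lambda_0\subset\dots\subset\Lambda_i$, varying in $\Lambda_{i+1}$ with all other data fixed. Set
$$Z^0=f(R)\cup\Omega^0,\qquad Z(p)=f(R)\cup\Omega .$$

*The gluing.* We claim that $\mathcal I_\Omega\to f_*\mathcal O_R(-E')$ is surjective. The polynomials with terms of degrees $2,\dots,m$ separate points and tangent vectors of $R\setminus E'$. By the usual dimension count, $f$ embeds $R\setminus E'$ in the complement of $\mathbb P\Lambda_n$. This proves (a), and the claim outside $\mathbb P\Lambda_n$.

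The components of $E'$ map isomorphically to $\mu$ general hyperplanes of $\mathbb P\Lambda_n$. Let $x\in\mathbb P\Lambda_a\setminus\mathbb P\Lambda_{a-1}$ lie on exactly $b$ of them (with $\Lambda_{-1}=0$). Such points form a set of dimension $a-b$. Near $x$, the scheme $\Omega$ lies in the linear space spanned by $\Lambda_n,y_a,\dots,y_n$, which has codimension at least $a$.

The derivatives of the $b$ branches of $f$ in the direction normal to $E'$ are given by the quadratic parts of the $q_j$. Their dependence modulo that linear space is a condition of codimension at least $a-b+1$. So for general $q_j$ they are independent at every such $x$. The linear equations of that space then generate $f_*\mathcal O_R(-E')$ at $x$, by Nakayama's lemma. This proves the claim, and the same statement follows for $\Omega^0$.

Therefore $\chi(\mathcal O_{Z(p)}(k))-\chi(\mathcal O_\Omega(k))$ and $\chi(\mathcal O_{Z^0}(k))-\chi(\mathcal O_{\Omega^0}(k))$ both equal
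$$\chi(f^*\mathcal O(k)(-E'))=\mu\binom{mk+n}{n}-\mu\binom{k+n}{n}.$$
This gives (b). It also shows that $w$ is the total dimension of the summands of $\Theta_k$ with $a(\alpha)\le i$, which gives (c).

The schemes $Z(p)\cap Z(p')$ and $Z^0$ agree outside $\mathbb P\Lambda_i\cap\mathbb P\Lambda_i'$. This set has dimension $i-1$, and is empty if $i=0$. Comparing Hilbert polynomials gives (d). ∎

**Notations 3.1.6.** We divide the $s$ exceptional divisors into groups, called *slots*.

* For $0\le i<n$ there are $s_i=\lfloor\delta s/((n+1)\mu_i)\rfloor$ slots of *type $i$*, each of size $\mu_i$. To each we attach the schemes of Lemma 3.1.5 for $(i,\mu_i)$, and we write $w_i$ for $w$.
* There are $s_*=\lfloor\delta s/(2n+2)\rfloor$ slots of *type $*$*, each of size $2$. To each we attach the schemes of Lemma 3.1.5 for $(0,2)$.
* Each remaining divisor is a slot of *type $n$*, and we attach to it the scheme of Lemma 3.1.4. There are at least $(1-\delta)s$ of these.

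Put $\kappa_i=(n+1)w_iw_n$ for $0\le i\le n$. For $i<n$ we have $\kappa_{i+1}=O(k^{n+i+1})$, with a constant independent of $\mu_0,\dots,\mu_i$. On the other hand, Lemma 3.1.5(c) gives $s_iw_i\ge c'(\mu_i-1)k^{n+i+1}$ for $d\gg 0$, with $c'>0$ independent of the $\mu$'s. So we can choose the constants $\mu_{n-1},\dots,\mu_0$, in this order, such that
$$s_iw_i\ge40\,\kappa_{i+1}\qquad(0\le i<n).\tag{4}$$
For $d\gg0$ we also have $w_0\le\dots\le w_n$ and $s_*>2\kappa_0$. Moreover $w_n$ is negligible compared with the number of slots of each type.

For a slot $z$, let $E_z$ be the union of its divisors. Let $p_z$ be its moving parameter, which is a flag or an element $g_z\in G$, and let $p'_z$ be an independent copy of $p_z$. We write $Z_z$ and $Z'_z$ for the corresponding schemes.

All our choices form an irreducible parameter space: the points with their bases, the sections of $M$, the auxiliary data of each slot (including $\psi$), and the $p_z,p'_z$. The subspaces below are rational functions on this space, and all statements refer to its general point. Slots of one type can be permuted, together with their points and data, by automorphisms of this space. This is the meaning of "by symmetry" below.

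Since the $\varepsilon_j$ are independent, the schemes attached to different slots are independent general translates under $GL(V)$. In particular they are disjoint. We also have $Z_z\cap Y=E_z$ as schemes. Indeed, $M(-E)$ is globally generated, so we can move $Y$ while keeping the $\varepsilon_j$ fixed. As $r>2n$, a general such $Y$ misses $Z_z$ outside $E_z$, and along $E_z$ their tangent spaces meet only in that of $E_z$.

**Lemma 3.1.7.** *For each slot $z$ in some set, let $D_z$ be $Z_z$, or $Z_z\cup Z'_z$, or, in type $n$, the collar $C_z$ or $g_z\Gamma$. Assume $\sum\deg D_z\le3\delta\deg L$. Let $x$ be one of these slots; if it has type $n$, assume $D_x\ne Z_x\cup Z'_x$. Put $E^\circ=D_x\cap Y$, which is $E_x$ or empty.*

*For $j\ge(n+2)k_1$, the forms of degree $j$ vanishing on $Y$ and on all $D_z$ with $z\ne x$ restrict onto $H^0(\mathcal O_{D_x}(j)(-E^\circ))$. In particular,*
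$$\langle D_x\rangle\cap\Big(\langle Y\rangle+\sum_{z\ne x}\langle D_z\rangle\Big)=\langle E^\circ\rangle .$$

**Proof.** The $D_z$ are general members of finitely many families independent of $d$. By (2),
$$\sum\dim\langle D_z\rangle_{k_1}\le(3\delta\eta^n+o(1))N,\qquad N(k_1)\sim\eta^rN .$$
By Lemma 2.3(a) the spaces $\langle D_z\rangle_{k_1}$ are independent. So any form of degree at least $k_1$ agrees on $D_x$ with one vanishing on the other $D_z$.

The divisor $E^\circ$ is Cartier on $D_x$, and $\mathcal I_Y(k_1)$ is globally generated. Hence $n+1$ general forms $F_0,\dots,F_n\in(I_Y)_{k_1}$ generate $\mathcal O_{D_x}(k_1)(-E^\circ)$. By Serre vanishing,
$$H^i(\mathcal O_{D_x}(j-(i+1)k_1)(iE^\circ))=0\qquad(1\le i\le n).$$
The Koszul complex then shows that every section of $\mathcal O_{D_x}(j)(-E^\circ)$ is a sum $\sum\varphi_aF_a$ with $\varphi_a\in S_{j-k_1}$. We may choose the $\varphi_a$ to vanish on the other $D_z$. The last assertion is the dual statement for $j=k$. ∎

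**3.1.8. The statement to be proved.** Let $J$ be the sum of $\langle Y\rangle$ and of the spaces $\langle Z^0_z\rangle$ for all slots not of type $n$. Put $Q=\operatorname{Sym}^kV/J$. Let $W_z,W'_z\subset Q$ be the images of $\langle Z_z\rangle,\langle Z'_z\rangle$. By Lemma 3.1.7, $W_z$ has dimension $w_i$ in type $i$ and $1$ in type $*$, and
$$\dim J+\sum_z\dim W_z=h^0(M^k)+sw_n .$$
By (3), $\rho_k$ has maximal rank as soon as the following statement holds.

**(R)** *The map $\bigoplus_zW_z\to Q$ is injective or surjective.*

### 3.2 Descending induction on the type.

**Notations 3.2.1.** Let $0\le i\le n$. A *pair of level $i$* is a pair $(T,F)$ such that:

* $T$ is a set of slots of types $i,\dots,n$, omitting at most $(i+1)w_n$ slots of each of these types;
* $F$ is a subspace of $\sum_{z\notin T}(W_z+W'_z)$;
* $F$ does not depend on $p_z,p'_z$ for $z\in T$, and it is invariant under the permutations of $T$ that preserve types.

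The pair is *direct* if the map $F\oplus\bigoplus_{z\in T}W_z\to Q$ is injective, and it *spans* if this map is surjective. Its *excess* is
$$\chi(T,F)=\dim F+\sum_{z\in T}\dim W_z-\dim Q .$$
We denote by $H(i)$ the following assertion.

*Let $(T,F)$ be a pair of level $i$ omitting at most $iw_n$ slots of each of the types $i,\dots,n$. If $\chi(T,F)<-\kappa_i$, it is direct. If $\chi(T,F)>\kappa_i$, it spans.*

Let $T_i$ be the set of slots of type $i$ in $T$, and put $T^+=T\setminus T_i$. For $x\in T_i$ set
$$U_x=W_x\cap\Big(F+\sum_{z\in T\setminus\{x\}}W_z\Big).$$
By symmetry $\dim U_x$ does not depend on $x$. The pair is *stationary* if $U_x\neq0$ and $U_x$ depends on no $p_z$ with $z\in T\setminus\{x\}$.

Consider the schemes $Z_z\cup Z'_z$, where $z$ runs over all slots except those of type $n$ in $T$. Their total degree is at most $(\delta+o(1))\deg L$. So for $i<n$, Lemma 3.1.7 shows that
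$$\text{the spaces } F \text{ and } W_x+W'_x\ (x\in T_i) \text{ are independent.}\tag{5}$$
Also $|T_i|\,w_i\ge20\kappa_{i+1}$ by (4).

**Lemma 3.2.2.** *Let $i<n$ and assume $H(i+1)$. Then every stationary pair of level $i$ with $|\chi(T,F)|\le2\kappa_{i+1}$ spans.*

**Proof.** Write $t=|T_i|$, $u=\dim U_x$ and $\kappa=\kappa_{i+1}$. Let $U'_x\subset W'_x$ be obtained from $U_x$ by substituting $p'_x$ for $p_x$. Put
$$F_1=F+\sum_{x\in T_i}U_x,\qquad F_2=F+\sum_{x\in T_i}(U_x+U'_x).$$
By stationarity, $(T^+,F_1)$ and $(T^+,F_2)$ are pairs of level $i+1$ to which $H(i+1)$ applies.

There is a relation $f+\sum_{z\in T}f_z=0$, with $f\in F$ and $f_z\in W_z$, in which some $f_x$ of type $i$ is nonzero. Each $f_x$ of type $i$ lies in $U_x$. By (5), $f+\sum_{x\in T_i}f_x$ is a nonzero element of $F_1$. So $(T^+,F_1)$ is not direct. Its excess is $\chi(T,F)-t(w_i-u)$, and $H(i+1)$ gives
$$t(w_i-u)\le3\kappa .$$
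By Lemma 3.1.5(d), $\dim(U_x+U'_x)\ge\frac32w_i-2(w_i-u)$. Using (5) again,
$$\chi(T^+,F_2)\ge\chi(T,F)+\tfrac12tw_i-2t(w_i-u)\ge-2\kappa+10\kappa-6\kappa>\kappa .$$
Hence $(T^+,F_2)$ spans. The space $F+\sum_{z\in T\setminus\{x\}}W_z$ contains $U_x$ and depends on neither $p_x$ nor $p'_x$, so it also contains $U'_x$. Therefore $(T,F)$ spans. ∎

**Lemma 3.2.3.** *If every stationary pair of level $n$ spans, then $H(i)$ holds for $0\le i\le n$.*

**Proof.** We use descending induction on $i$. Let $(T,F)$ be as in $H(i)$. If $i<n$, apply $H(i+1)$ to $(T^+,F+\sum_{x\in T_i}W_x)$. By (5) this settles the case $|\chi(T,F)|>\kappa_{i+1}$. So for $i<n$ we assume $|\chi(T,F)|\le\kappa_{i+1}$.

Fix $x\in T_i$. We use two operations. In each, we choose one slot $z\ne x$ of every type $i,\dots,n$ in $T$, and delete the chosen slots from $T$. In a *removal*, $F$ is unchanged. In a *doubling*, the spaces $W_z+W'_z$ of the chosen slots are added to $F$. Each operation changes the excess by at most $(n+1)w_n$. So at most $w_i$ operations produce a pair of level $i$ and change the excess by at most $\kappa_i$.

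Every pair $(T,F)$ obtained in this way has two properties. First, if it is stationary, it spans. This is the hypothesis for $i=n$, and Lemma 3.2.2 for $i<n$. Second, if it is not direct, then $U_x\ne0$. For $i=n$ this follows from symmetry. For $i<n$ we also use that $(T^+,F)$ has excess at most $-18\kappa_{i+1}$, and so is direct.

Suppose that an operation leaves $U_x\neq0$ unchanged. Then $U_x$ does not depend on $p_z$ for the chosen slots. This is clear for a removal. After a doubling, $U_x$ is symmetric in $p_z$ and $p'_z$, and before it, $U_x$ did not depend on $p'_z$. By symmetry, the pair preceding the operation is stationary.

Let $\chi(T,F)<-\kappa_i$, and suppose that the pair is not direct. Perform $w_i$ doublings. The dimension of $U_x$ does not decrease and stays between $1$ and $w_i$, so some doubling leaves it unchanged. We obtain a stationary pair of negative excess. Such a pair cannot span, which is a contradiction.

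Let $\chi(T,F)>\kappa_i$, and perform $w_i$ removals. The excess stays positive, so $U_x$ stays nonzero, and some removal leaves it unchanged. The preceding pair is stationary, so it spans. Then the original pair spans too. ∎

### 3.3 The initial case and proof of Theorem 1.1.

**Lemma 3.3.1.** *Every stationary pair $(T,F)$ of level $n$ spans.*

**Proof.** For $z\in T$ let $\tilde U_z$ be the preimage of $U_z$ in $\langle Z_z\rangle$. Fix $x\in T$, and let $B\subset\operatorname{Sym}^kV$ be the preimage of
$$F+\sum_{z\in T\setminus\{x\}}U_z .$$
In any relation among $F$ and the $W_z$, the component in $W_z$ lies in $U_z$. Hence $\tilde U_x\subset B$. By stationarity $B$ does not depend on $g_x$.

*Case 1: $\dim U_x\ge w_n/3$.* Put $h=w_n-\dim U_x$. By the same remark on relations, $\bigoplus_{z\in T\setminus\{x\}}W_z/U_z$ injects into $\operatorname{Sym}^kV/B$. The space $B\cap\langle g_x\Gamma\rangle$ has codimension at most $h$ in $\langle g_x\Gamma\rangle$, and $h\le\frac23w_n\le\frac34\omega(k)$. So Lemma 2.5(b) gives
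$$(|T|-1)\,h\le N-\dim B\le\frac{4N}{5\omega(k)}\,h .$$
We have $|T|-1\ge0.98\,s$. By (2), $N/\omega(k)\sim\deg L/(m-2)^n\le s/(1-\delta)^2<1.03\,s$. This forces $h=0$ and $B=\operatorname{Sym}^kV$. So the pair spans.

*Case 2: $\dim U_x<w_n/3$.* We show that this case does not occur. Put $D_z=C_z$ for $z\in T\setminus\{x\}$, and $D_z=Z_z\cup Z'_z$ for $z\notin T$. The total degree of these schemes is at most $(2\delta+o(1))\deg L$. Set
$$B_0=\langle Y\rangle+\sum_{z\ne x}\langle D_z\rangle,\qquad u=\dim(\psi_x\cdot\tilde U_x)=\dim\tilde U_x/(\tilde U_x\cap\langle C_x\rangle).$$
By symmetry $u$ is the same for all slots of $T$, so
$$\dim(B+B_0)/B_0\le su .$$
We have $u\le\dim U_x<w_n/3$. Also $u>0$. Otherwise $\tilde U_x\subset\langle C_x\rangle\cap B_0=\langle E_x\rangle$ by Lemma 3.1.7, and $U_x$ would be zero.

Let $\varphi$ be general among the forms of degree $j=(n+2)k_1$ that vanish on $Y$ and on the $D_z$, $z\ne x$. This space of forms does not depend on $g_x$. By Lemma 3.1.7 with $D_x=g_x\Gamma$, it maps onto $(S/I_{g_x\Gamma})_j$. So Lemma 2.6 gives $\dim(\varphi\psi_x\cdot\tilde U_x)\ge0.9\,u$.

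Put $k'=k-j-\deg\psi_x$ and $B'=\varphi\psi_x\cdot B\subset\operatorname{Sym}^{k'}V$. Since $\varphi$ kills $B_0$, we have $\dim B'\le su$. The space $B'$ does not depend on $g_x$, and it meets $\langle g_x\Gamma\rangle_{k'}$ in dimension at least $0.9\,u$. As $j\le k/(40r)$, we have $\omega(k')\ge0.9\,w_n$ and $N(k')/\omega(k')\ge0.9\,s$. In particular $0.9\,u\le\frac25\omega(k')$. Lemma 2.5(a) now gives
$$su\ge\dim B'\ge\tfrac32\,(0.9\,s)(0.9\,u)>su,$$
a contradiction. ∎

**Corollary 3.3.2.** *Statement* (R) *holds.*

**Proof.** By Lemmas 3.2.3 and 3.3.1, $H(0)$ holds. Let $T$ be the set of all slots of types $0,\dots,n$. Let $F=\sum W_x$ and $F'=\sum(W_x+W'_x)$, where $x$ runs over the slots of type $*$. By Lemmas 3.1.5 and 3.1.7, $\dim F=s_*$ and $\dim F'=2s_*$. If $|\chi(T,F)|>\kappa_0$, then (R) follows from $H(0)$.

Otherwise, since $s_*>2\kappa_0$, the pair $(T,0)$ is direct and the pair $(T,F')$ spans. Suppose that the map in (R) is not injective. Then some line $W_x$ of type $*$ lies in the sum of the other $W_z$, and by symmetry every such line does. That sum does not depend on $p_x$, so it contains $W'_x$ as well. The image of the map in (R) thus contains $F'$, and so it is $Q$. ∎

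**Proof of Theorem 1.1.** Let $d\gg0$. By 3.1.8 and Corollary 3.3.2, $\rho_k$ has maximal rank for $k=k^*-1$ and $k=k^*$. So $\rho_{k^*-1}$ is injective and not surjective, and $\rho_{k^*}$ is surjective. The first fact implies that $\rho_k$ is injective for all $k<k^*$, and that $\mathcal I_X$ is not $k^*$-regular.

For $d\gg0$ we have $k^*>n$, and $H^i(X,L^j)=0$ for all $i,j\ge1$. Together with $H^1(\mathcal I_X(k^*))=0$, this shows that $\mathcal I_X$ is $(k^*+1)$-regular. Hence $\rho_k$ is surjective for all $k\ge k^*$. ∎
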